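\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\e{\varepsilon}
\def\l{\lambda}

\title[Breakdown without a gradient catastrophe]{Breakdown of the
semiclassical limit of the focusing NLS equation without a gradient
catastrophe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For analytic initial data, the solution of the semiclassical focusing NLS
equation follows an elliptic system of Euler type for a short time. It has
been expected to do so until the solution of that system becomes singular.
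We show that this is false for an open set of analytic data. For these data
the elliptic system has an analytic solution for all positive times, and its
density tends to zero. The NLS solution, in contrast, keeps a fixed amount of
mass above a fixed height, at all times and for all small $\e$. The proof
uses the exact WKB method to find at least a constant times $1/\e$
eigenvalues of the associated non-self-adjoint Dirac operator, which the
elliptic system does not detect.
\end{abstract}

\maketitle

\section{Introduction: Motivation}

The semiclassical limit of the focusing nonlinear Schr\"odinger equation has
been studied for more than thirty years. The setting is the initial value
problem
\begin{equation}\label{nls}
i\e\psi_t+\frac{\e^2}{2}\psi_{xx}+|\psi|^2\psi=0,\qquad
\psi(x,0)=A(x)e^{iS(x)/\e},
\end{equation}
where $A>0$ and $S$ are real analytic and independent of $\e$. As $\e\to0$,
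the density $|\psi|^2$ and the velocity $\e\im(\psi_x/\psi)$ formally
converge to the solution of
\begin{equation}\label{euler}
\rho_t+(\rho u)_x=0,\quad u_t+uu_x=\rho_x,\qquad (\rho,u)|_{t=0}=(A^2,S').
\end{equation}

For the defocusing equation the corresponding system is hyperbolic, and
Grenier \cite{gre} proved that it gives the limit for as long as its solution
is smooth. The system \eqref{euler} is elliptic, which is the reason for
assuming analytic data; see \cite{met,cm} for what can happen otherwise.
P.~G\'erard \cite{ger} proved convergence on a time interval determined by
analytic norms of the data (see also \cite{tho,cg}). This interval need not
reach the end of the life span of $(\rho,u)$.

Results for longer times come from inverse scattering. They concern soliton
ensembles \cite{kmm}, data with explicit scattering coefficients \cite{tvz},
and bell-shaped data with $S=0$ \cite{fk}; the spectral side is surveyed in
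\cite{fhk2}. In the examples that have been worked out, the first
oscillations appear where the solution of \eqref{euler} first becomes
singular. This point is called the gradient catastrophe. Dubrovin, Grava and
Klein \cite{dgk} conjectured that for generic analytic data $\psi$ has a
universal Painlev\'e~I profile there, and Bertola and Tovbis \cite{bt} proved
this for a class of scattering data. That description of the onset of
oscillations presupposes a positive answer to the following question, for
which we know of no earlier proof or counterexample.

\medskip
\emph{For analytic data, does $|\psi|^2$ converge to $\rho$ for as long as
the solution of \eqref{euler} remains analytic?}
\medskip

We show that the answer is no, even for generic data. We give an open set of
analytic data for which \eqref{euler} never develops a singularity, and for
which $|\psi|^2$ stays away from $\rho$ in $L^1$ at every time beyond a fixed
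one. The second moments of the two densities also differ, so the discrepancy
is visible in an averaged quantity.

The following picture suggested the construction; no proof depends on it. The
phase $S=x^2/2$ makes the fluid expand. Complex singularities of $(\rho,u)$
approach the real axis with speed $\sqrt\rho$, so a singularity placed in the
dilute tail never arrives. In \eqref{nls}, however, the singularity also
emits an exponentially small wave. The dense part of the fluid overtakes this
wave, and the modulational instability amplifies it to order one.

Our main tool is the exact WKB method in the form that Fujii\'e and Kamvissis
\cite{fk} used for the Zakharov--Shabat system, following \cite{gg,fln}. The
divergent WKB expansion is replaced by a convergent series, and a Wronskian
is evaluated along a progressive path, which may cross a branch cut. Data
with a fast phase were treated by complex WKB methods in \cite{mil,fhk1}. We
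use a path that runs between a turning point and a nearby pole of $A$. It
gives a \emph{lower} bound for an exponentially small scattering coefficient.
That the nearest complex turning point governs such a coefficient is the
Landau--Dykhne principle of adiabatic theory \cite{jkp}. The lower bound
forces the existence of many solitons, and an inequality for the Dirac
operator shows that their mass cannot disperse.

Section 2 states the assumptions and results. Section 3 sets up the exact WKB
method, and Section 4 applies it to the transmission coefficient of explicit
data. Section 5 deals with the eigenvalues, and Section 6 draws the
consequences for \eqref{nls}. Appendix A solves \eqref{euler}, and Appendix B
treats the cases in which convergence holds.

\section{Assumptions and results}

We write $S'(x)=x+v(x)$ and assume throughout:

\begin{description}
\item[(A1)] $A$ and $v$ are holomorphic in a simply connected domain $D$ with
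$\R\subset D\subset\{|\im x|<1\}$, which coincides with this strip outside a
bounded set. They satisfy $|A|+|v|\le Ce^{-|\re x|}$ in $D$. On $\R$ they are
real and $A>0$.
\end{description}

The initial datum is then a Schwartz function, and \eqref{nls} has a global
solution in the Schwartz class. Its mass is $M=\int_\R A^2dx$. We put
$A_0=\max_\R A$.

The next assumption compares the amplitude with the \emph{local} radius of
analyticity. The absolute constant $c_0>0$ is fixed in Appendix A.

\begin{description}
\item[(A2)] There is $r_0>0$ such that every real point is the centre of a
disc in $D$, of some radius $r\ge r_0$, on which $|A|\le c_0r$ and
$|v'|\le c_0$.
\end{description}

\begin{theorem}\label{global}
Assume (A1) and (A2). Then \eqref{euler} has a real analytic solution on
$\R\times[0,\infty)$, and
$$
0<\rho(x,t)\le\frac{2A_0^2}{1+t}.
$$
\end{theorem}

There is no other analytic solution, since the equations determine its Taylor
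series at $t=0$.

We turn to the Dirac operator. For a Schwartz function $q$ and
$\l\in\C_+=\{\im\l>0\}$, consider
\begin{equation}\label{zs}
\e\mathbf g'=\begin{pmatrix}-i\l&q\\-\bar q&i\l\end{pmatrix}\mathbf g .
\end{equation}
The Jost solutions are fixed by $e^{i\l x/\e}\mathbf g^l\to(1,0)^T$ as
$x\to-\infty$ and $e^{-i\l x/\e}\mathbf g^r\to(0,1)^T$ as $x\to+\infty$.
Their Wronskian $a(\l)=\det(\mathbf g^l,\mathbf g^r)$ is the inverse of the
transmission coefficient. We use the following classical facts \cite{zs,ft}.
The function $a$ is holomorphic in $\C_+$, and its zeros $\l_j$ are the
eigenvalues; we count them with multiplicity. One has
$e^{i\l x/\e}\mathbf g^l\to(a(\l),0)^T$ as $x\to+\infty$, and
\begin{equation}\label{large}
-\e Y\log|a(iY)|\to\tfrac12\|q\|_2^2\qquad(Y\to+\infty).
\end{equation}
Finally, if $q=\psi(\cdot,t)$, then $a$ is independent of $t$. Unless another
$q$ is specified, $a$ refers to this case.

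Put $\Delta(x)=\l+S'(x)/2$. Let $\gamma$ be a piecewise $C^1$ path $x(s)$,
$s\in\R$, in $D\cap\{\im x\ge0\}$. We require it to begin and end with
horizontal half-lines and to run from $\re x=-\infty$ to $\re x=+\infty$. We
call $\gamma$ \emph{progressive} for $\l$ if $\Delta^2+A^2$ has a continuous
square root $R\ne0$ along $\gamma$ such that
$$
\im(R\dot x)>0,\qquad R/\Delta\to1\ \text{ at both ends}.
$$
Its \emph{action} is
$$
I_\gamma(\l)=-i\int_\gamma(R-\Delta)\,dx .
$$
If $\im\l>A_0$, the real axis is progressive, with
$R=(\Delta+iA)^{1/2}(\Delta-iA)^{1/2}$ and principal roots. The function
$I_\R$ is holomorphic in this half-plane.

\begin{description}
\item[(A3)] There are a connected open set $Q\subset\C_+$ and a holomorphic
function $F$ on $Q$ that equals $I_\R$ on a nonempty open subset of
$Q\cap\{\im\l>A_0\}$. Moreover, some $\l_0\in Q$ has a progressive path
$\gamma$ with $\re I_\gamma(\l_0)>\re F(\l_0)$.
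\end{description}

\begin{theorem}\label{eig}
Assume (A1) and (A3). Then there is $\nu>0$ such that, for all small $\e$, at
least $\nu/\e$ eigenvalues lie in $\{\im\l>\nu\}$.
\end{theorem}

\begin{theorem}\label{main}
Assume (A1), (A2) and (A3). Then there are $c,\e_0,T>0$ with the following
properties for $0<\e<\e_0$. For every $t\in\R$,
\begin{equation}\label{stay}
\int_{\{|\psi(x,t)|>c\}}|\psi(x,t)|^2dx\ge c .
\end{equation}
For every $t\ge T$,
\begin{equation}\label{fail}
\int_\R\bigl||\psi|^2-\rho\bigr|\,dx\ge\frac c2,\qquad
\int_\R x^2\bigl(|\psi|^2-\rho\bigr)\,dx\ge\frac{c^3t^2}{4}.
\end{equation}
\end{theorem}

We now give data that satisfy all three assumptions. For $\eta>0$ and $L>1$
put $\delta=L^{-3}$, $\ell=\delta^2/(L\cosh L)$, and
\begin{equation}\label{AL}
A_L(x)=\Bigl(\eta+\frac{\delta^2(x-L)}{(x-L)^2+\delta^2}\Bigr)\sech x .
\end{equation}
We remove from the strip two notches containing the poles $L\pm i\delta$:
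$$
D=\{|\im x|<1\}\setminus
\{|\re x-L|\le\ell/4,\ |\im x|\ge\delta-\ell/4\}.
$$
Let $\mathcal B$ be the real Banach space of holomorphic functions on $D$
that are real on $\R$ and have finite norm
$\|f\|_{\mathcal B}=\sup_De^{|\re x|}|f(x)|$.

\begin{theorem}\label{example}
For every sufficiently small $\eta>0$ and every $L\ge L_0(\eta)$ there is
$\kappa>0$ such that (A1), (A2) and (A3) hold whenever
$$
\|A-A_L\|_{\mathcal B}+\|v\|_{\mathcal B}<\kappa .
$$
\end{theorem}

\begin{remark}
This open set contains entire data. The complement of $\overline D$ in the
Riemann sphere is connected and locally connected at $\infty$. By Arakelyan's
theorem \cite{gai}, $e^{x^2}A_L$ is therefore a uniform limit on
$\overline D$ of entire functions $g$. After symmetrization these are real on
$\R$, and then $e^{-x^2}g\to A_L$ in $\mathcal B$.
\end{remark}

For comparison we record when convergence does hold. The first assertion
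below is a version of G\'erard's theorem.

\begin{proposition}\label{conv}
Assume (A1) and (A2), with $v=0$. There is $t_0>0$ such that
$|\psi|^2\to\rho$ uniformly on $\R\times[0,t_0]$ as $\e\to0$. If
$A=\eta\sech x$ with $\eta$ small, the convergence is uniform on
$\R\times[0,\infty)$.
\end{proposition}

\begin{corollary}
Let $S=x^2/2$ and let $\eta$ be small. For $A=\eta\sech x$, one has
$|\psi|^2\to\rho$ in $L^1(\R)$ at every time $t\ge0$. Every Schwartz
neighbourhood of this amplitude contains a positive analytic amplitude for
which \eqref{euler} has a global analytic solution, and for which this
convergence holds for small $t$ and fails for all large $t$.
\end{corollary}

\begin{proof}
The two densities have the same integral, so pointwise convergence implies
convergence in $L^1$. The $k$-th derivative of $A_L-\eta\sech x$ is
$O(\delta^2e^{-|x|})$ for $x\le L/2$ and $O(\delta^{1-k}e^{-x})$ for
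$x\ge L/2$. Hence $A_L\to\eta\sech x$ in the Schwartz class as $L\to\infty$.
Now apply the results above.
\end{proof}

\begin{remark}
We do not determine the exact time at which convergence is lost, or the limit
after that time. Our results make no claim about the Painlev\'e~I profile for
data whose solution does follow \eqref{euler} up to a catastrophe.
\end{remark}

\section{Exact WKB method for the Zakharov--Shabat system with a phase}

In this section $\l\in\C_+$ is fixed and only (A1) is assumed. The
construction is that of \cite[Section 3]{fk}, carried out along a single
path.

Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. For $q=Ae^{iS/\e}$,
the substitution $\mathbf g=e^{iS\sigma_3/(2\e)}\mathbf f$ turns \eqref{zs}
into
\begin{equation}\label{sys}
\e\mathbf f'=(-i\Delta\sigma_3+iA\sigma_2)\mathbf f .
\end{equation}
The solutions of \eqref{sys} are holomorphic in $D$. Let
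$\mathbf f^l,\mathbf f^r$ correspond to the Jost solutions, so that
$a=\det(\mathbf f^l,\mathbf f^r)$. Put $\phi=\l x+S/2$, so that
$\phi'=\Delta$.

\begin{lemma}\label{jost}
On every line $\im x=y\in[0,1)$ one has
$e^{i\phi/\e}\mathbf f^l\to(1,0)^T$ as $\re x\to-\infty$, and
$e^{-i\phi/\e}\mathbf f^r\to(0,1)^T$ as $\re x\to+\infty$.
\end{lemma}

\begin{proof}
If $x_0$ is large, then $\im\Delta\ge\frac12\im\l$ in the half-strip
$\re x<-x_0$, $0\le\im x<1$. Consider there the equations
$$
m_1(x)=1+\frac1\e\int_{-\infty}^xAm_2\,dx',\qquad
m_2(x)=-\frac1\e\int_{-\infty}^xe^{2i(\phi(x)-\phi(x'))/\e}Am_1\,dx',
$$
with horizontal paths of integration. The exponential has modulus at most
$1$, and $A$ is uniformly integrable on these paths. The Volterra series
therefore converges uniformly. Its sum $\mathbf m$ is holomorphic and tends
to $(1,0)^T$ as $\re x\to-\infty$. The function $e^{-i\phi/\e}\mathbf m$
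solves \eqref{sys} and equals $\mathbf f^l$ on the real axis, hence in the
half-strip. The proof for $\mathbf f^r$ is the same.
\end{proof}

\begin{theorem}\label{wkb}
If $\gamma$ is progressive for $\l$, then
$$
a(\l)=\pm e^{I_\gamma(\l)/\e}(1+o(1))\qquad(\e\to0).
$$
\end{theorem}

\begin{proof}
Define $\vartheta$ continuously along $\gamma$ by $\Delta=R\cos\vartheta$,
$A=R\sin\vartheta$ and $\vartheta(-\infty)=0$. Then
$\vartheta(+\infty)\in2\pi\mathbb Z$. Put
$$
h(s)=\frac i2\dot\vartheta=\frac{i(\Delta A'-A\Delta')}{2R^2}\,\dot x,\qquad
z(s)=-i\phi(x(s))-i\int_{-\infty}^s(R-\Delta)\dot x\,ds'.
$$
By (A1), $h$ is integrable. Since $\dot z=-iR\dot x$, the function $\re z$ is
strictly increasing.

The matrix in \eqref{sys} equals
$-iR\,e^{-i\vartheta\sigma_1/2}\sigma_3e^{i\vartheta\sigma_1/2}$. Therefore
$$
\mathbf f=e^{z/\e}e^{-i\vartheta\sigma_1/2}
\begin{pmatrix}w_{\rm even}\\w_{\rm odd}\end{pmatrix}
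$$
solves \eqref{sys} along $\gamma$ provided that
$$
\dot w_{\rm even}=hw_{\rm odd},\qquad
\dot w_{\rm odd}+\frac{2\dot z}{\e}w_{\rm odd}=hw_{\rm even}.
$$
We take $w_{\rm even}=\sum_{n\ge0}w_{2n}$ and
$w_{\rm odd}=\sum_{n\ge1}w_{2n-1}$, where $w_0=1$ and
$$
w_{2n-1}(s)=\int_{-\infty}^se^{-2(z(s)-z(s'))/\e}h\,w_{2n-2}\,ds',\qquad
w_{2n}(s)=\int_{-\infty}^sh\,w_{2n-1}\,ds'.
$$
Thus $w_n(s)$ is the integral over $s_1<\dots<s_n<s$ of
$h(s_1)\cdots h(s_n)$ times exponentials of modulus at most $1$. It follows
that $|w_n|\le\|h\|_1^n/n!$, and the series converge uniformly in $s$ and
$\e$. For $n\ge2$, one of the exponentials is $e^{-2(z(s_2)-z(s_1))/\e}$,
which tends to $0$ with $\e$. By dominated convergence,
$w_{\rm even}(+\infty)\to1$ as $\e\to0$.

At the left end of $\gamma$ we have $e^{i\phi/\e}\mathbf f\to(1,0)^T$ and
$e^{-i\phi/\e}\to0$. By Lemma \ref{jost}, the constant
$\det(\mathbf f,\mathbf f^l)$ vanishes and $\mathbf f=\mathbf f^l$. At the
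right end, $z+i\phi\to I_\gamma(\l)$ and
$e^{-i\vartheta\sigma_1/2}$ tends to plus or minus the identity. Evaluating
the Wronskian there with Lemma \ref{jost}, we obtain
$$
a(\l)=\det(\mathbf f,\mathbf f^r)
=\pm e^{I_\gamma(\l)/\e}\,w_{\rm even}(+\infty).\qedhere
$$
\end{proof}

\section{Transmission coefficient}

By Theorem \ref{wkb}, the exponential size of $a(\l)$ is given by an action.
We now compare the two actions in (A3) for data near \eqref{AL}. We always
take $\kappa\le\delta\le\eta/4$. We use the bound
$|\sech x|\le4e^{-|\re x|}$ for $|\im x|\le1$, and the identity
\begin{equation}\label{poles}
A_L-\eta\sech x=\frac{\delta^2\sech x}{2}
\Bigl(\frac1{x-x_*}+\frac1{x-\bar x_*}\Bigr),\qquad x_*=L+i\delta .
\end{equation}

\subsection{Continuation of the action of the real axis}

Let $Q=\{\l\in\C_+;\ |\re\l|<1/16\}$.

\begin{lemma}\label{outer}
If $\eta$ is small and $L\ge L_0(\eta)$, there is a holomorphic function $F$
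on $Q$ such that $F=I_\R$ for $\im\l>1$, and
$$
\re F(i\mu)\le-2\eta^2\qquad(0<\mu\le\delta).
$$
\end{lemma}

\begin{proof}
Let $\Gamma$ be the real axis with $[-\frac12,\frac12]$ replaced by the upper
semicircle of radius $\frac12$. For $x\in\Gamma$ and $\l\in Q$ we have
$$
|\l+x/2|\ge|\re\l+x/2|\ge3/16,
$$
and hence $|\Delta|\ge1/8$. By \eqref{poles},
$A=\eta\sech x+O(\delta e^{-|\re x|})$ on $\Gamma$. For small $\eta$ we may
therefore define, with the principal root,
$$
F(\l)=-i\int_\Gamma\Delta\bigl((1+A^2/\Delta^2)^{1/2}-1\bigr)\,dx .
$$
This function is holomorphic in $Q$. If $\im\l>1$, the integrand is
holomorphic in the half-disc, so $F=I_\R$ by Cauchy's theorem. Expanding the
root gives, with absolute constants,
$$
F(i\mu)=-i\eta^2\int_\Gamma\frac{\sech^2x}{x}\,dx+O(\eta^4+\delta)
=-\pi\eta^2+O(\eta^4+\delta).
$$
Here the integral equals $-i\pi$ because the integrand is odd and has residue
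$1$ at the origin. We first choose $\eta$ small and then $L$ large.
\end{proof}

\subsection{A progressive path passing under the pole}

\begin{lemma}\label{path}
Fix $\eta$ and let $L\ge L_0(\eta)$. If $\mu\in(0,\delta]$ and $\kappa$ are
sufficiently small, then $\l_0=i\mu$ has a progressive path $\gamma$ with
$\re I_\gamma(\l_0)\ge-\eta^2$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\eta$ but not on $L$, and $o(1)$
refers to $L\to\infty$. In Steps 1 and 2 we take $A=A_L$, $v=0$ and $\l=0$,
so that $\Delta=x/2$.

\emph{Step 1: the arc through the dense region.} Let
$$
R_0(x)=(x^2/4+\eta^2\sech^2x)^{1/2}
$$
be the root that is positive on $\R$. It is holomorphic in a strip around
$\R$. In a smaller strip, $|R_0|$ is bounded below and $R_0'$, $R_0''$ are
bounded. Consider the arc
$$
x(s)=s+iy(s),\qquad y(s)=\frac{\beta e^{-s/L}}{R_0(s)},\qquad
-L\le s\le L-\delta,
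$$
where $\beta$ is chosen so that $y(L-\delta)=2\delta$. Then $\beta$ is
comparable to $L\delta=L^{-2}$, and $y,y'=O(\beta)$. The arc starts at a
point $x_0$ with $\re x_0=-L$ and $\delta\le\im x_0\le C\delta$. It ends at
$x_1=x_*+\delta(-1+i)$. Taylor's formula gives
$$
\im\bigl(R_0(x)\dot x\bigr)=(yR_0)'(s)+O(\beta^2)
=-\frac\beta Le^{-s/L}+O(L^{-4})\le-\frac\delta2 .
$$
The last inequality holds because
$\beta e^{-s/L}\ge2\delta R_0(L-\delta)\ge\delta(L-\delta)$.

On the arc, \eqref{poles} is $O(\delta^2)$. Indeed, for $s\le L-1$ the poles
are at distance at least $1$, and for $s\ge L-1$ the expression is
$O(\delta e^{-L})$. Hence $\Delta^2+A_L^2$ has a root
$R=-R_0+O(\delta^2)$ along the arc, and $\im(R\dot x)>0$. Note that
$R=\Delta(1+o(1))$ at $x_0$, whereas $R=-\Delta(1+o(1))$ at $x_1$.

\emph{Step 2: the passage under the pole.} We continue along the polygon with
vertices $x_1$ and
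$$
x_2=x_*+\ell(-3-i/2),\quad x_3=x_*+\ell(3-i/2),\quad x_4=x_*+\delta(1+i).
$$
It lies in $D$. Put $\zeta=(x-x_*)/\ell$. On the polygon we have
$|\zeta|\ge\frac12$, $|x-x_*|\le2\delta$ and $|x-\bar x_*|\ge\delta$. By
\eqref{poles} and the definition of $\ell$, it follows that
$A_L/\Delta=\zeta^{-1}+o(1)$ uniformly. Thus
$$
R^2=\frac{L^2}{4}\bigl(1+\zeta^{-2}+o(1)\bigr).
$$

On $[x_1,x_2]$ we have $|\zeta|\ge3$, so the principal root
$(1+\zeta^{-2})^{1/2}$ has argument less than $\pi/16$ in absolute value. By
continuity from $x_1$, we have $R=-\frac L2((1+\zeta^{-2})^{1/2}+o(1))$. The
direction of the segment is $e^{-i\pi/4}+o(1)$. Hence $\im(R\dot x)>0$.

On $[x_2,x_3]$ we have $\zeta=r-i/2$ with $-3\le r\le3$. The number
$1+\zeta^{-2}$ has imaginary part $r/|\zeta|^4$ and equals $-3$ at $r=0$. It
therefore avoids $[0,\infty)$, and it has a continuous root whose imaginary
part is bounded below by a positive constant. This root is minus the
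principal root at $r=-3$, and it is the principal root at $r=3$. It agrees
with $2R/L$ up to $o(1)$. Hence $\im R>0$ on this horizontal segment.

On $[x_3,x_4]$ we then have $R=\frac L2((1+\zeta^{-2})^{1/2}+o(1))$, and the
direction is $e^{i\pi/4}+o(1)$. Again $\im(R\dot x)>0$. At $x_4$ we have
returned to the branch $R=\Delta(1+o(1))$.

\emph{Step 3: perturbation and the two ends.} Let $\gamma_c$ be the compact
path from $x_0$ to $x_4$ just constructed. The strict inequality
$\im(R\dot x)>0$ on $\gamma_c$ persists for $\l=i\mu$ and for the perturbed
data, if $\mu$ and $\kappa$ are small enough. So do the branches at $x_0$ and
$x_4$.

We complete $\gamma_c$ by horizontal half-lines to the left of $x_0$ and to
the right of $x_4$. On them we take $R=\Delta(1+A^2/\Delta^2)^{1/2}$, which
matches the branches at $x_0$ and $x_4$. There we have
$$
\im\Delta\ge\delta/4,\qquad |R-\Delta|\le Ce^{-2|\re x|}\le Ce^{-2L}.
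$$
Hence $\im R>0$, and the full path $\gamma$ is progressive.

Finally, $\im\int_{\gamma_c}R\,dx>0$, and so
$$
\re I_\gamma(i\mu)=\im\int_\gamma(R-\Delta)\,dx
\ge-\im\bigl(\phi(x_4)-\phi(x_0)\bigr)-Ce^{-2L}\ge-CL\delta .
$$
We used $\im x_0,\ \im x_4,\ \mu,\ \kappa=O(\delta)$. Since
$L\delta=L^{-2}$, the right-hand side exceeds $-\eta^2$ for large $L$.
\end{proof}

\subsection{Proof of Theorem \ref{example}}

The function $A_L$ belongs to $\mathcal B$, and
$A_L\ge(\eta-\delta/2)\sech x$ on $\R$. This gives (A1).

For (A2), first let the centre of the disc be at most $L-2$, and take
$r=\frac12$. On the disc $|A_L|\le8\eta$, which is at most $c_0r/2$ for small
$\eta$. For the other centres take $r=\delta/4$. On these discs
$|A_L|\le Ce^{-L}$, which is at most $c_0r/2$ for large $L$. By Cauchy's
inequality $|v'|\le C\kappa/\delta$ on all the discs. Hence (A2) holds for
small $\kappa$.

Lemmas \ref{outer} and \ref{path} give
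$\re I_\gamma(i\mu)\ge-\eta^2>\re F(i\mu)$, which is (A3). \qed

\section{Eigenvalues}

We begin with two identities for \eqref{zs} with an arbitrary Schwartz
potential $q$. Let $\l=s+iy\in\C_+$ and $\mathbf g=\mathbf g^l$, and put
$$
p=\frac{|g_2|^2}{|\mathbf g|^2},\qquad
n=\frac{g_2\bar g_1}{|\mathbf g|^2}.
$$
Then $0\le p\le1$ and $|n|^2=p(1-p)\le\min(p,\frac14)$. From \eqref{zs} we
get
$$
\e(|\mathbf g|^2)'=2y(1-2p)|\mathbf g|^2,\qquad
\e(g_2\bar g_1)'=2is\,g_2\bar g_1-\bar q(1-2p)|\mathbf g|^2 .
$$
The function $e^{-yx/\e}|\mathbf g|$ tends to $1$ at $-\infty$ and to
$|a(\l)|$ at $+\infty$. Consequently,
\begin{gather}
-\e\log|a(\l)|=2y\int_\R p\,dx,\label{ap}\\
(\e\partial_x-2i\l)\,n=-\bar q+2\bar qp+4ypn .\label{bloch}
\end{gather}
In particular $|a|\le1$ in $\C_+$.

\subsection{Proof of Theorem \ref{eig}}

We use the following compactness theorem \cite[Theorem 4.1.9]{hor}. Let $U_k$
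be subharmonic in a domain and uniformly bounded above, and suppose that they
do not tend to $-\infty$ locally uniformly. Then a subsequence converges in
$L^1_{\rm loc}$ to a subharmonic function $U$. Along this subsequence
$\limsup U_k\le U$ everywhere, with equality almost everywhere.

Choose a connected open set $Q'\Subset Q$ that contains $\l_0$ and a disc on
which $F=I_\R$. It is enough to show that $\liminf_{\e\to0}\e N_\e>0$, where
$N_\e$ is the number of zeros of $a$ in $Q'$. Suppose instead that
$\e N_\e\to0$ along a sequence.

The functions $U_\e=\e\log|a|$ are subharmonic and nonpositive. By Theorem
\ref{wkb}, they converge pointwise to $\re F$ on the disc. Let $U$ be a limit
given by the compactness theorem. The Laplacian of $U_\e$ is a positive
measure of mass $2\pi\e N_\e$ on $Q'$, so $U$ is harmonic in $Q'$. It equals
$\re F$ on the disc, and therefore in all of $Q'$. Applying Theorem \ref{wkb}
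at $\l_0$, we find
$$
\re I_\gamma(\l_0)=\lim U_\e(\l_0)\le U(\l_0)=\re F(\l_0).
$$
This contradicts (A3). \qed

\subsection{The mass of the solitons}

The classical trace formula \cite{zs,ft} implies
$\|q\|_2^2\ge4\e\sum_j\im\l_j$. The next inequality says that the mass which
belongs to eigenvalues away from $\R$ lies where $|q|$ is not small. Its
constants do not depend on $\e$.

\begin{proposition}\label{mass}
Let $q$ be a Schwartz function and let $0<c\le y$. Then
$$
\int_{\{|q|>c\}}|q|^2dx\ \ge\
4\e\sum_j(\im\l_j-y)_+-\frac{4c}{y}\,\|q\|_2^2 .
$$
\end{proposition}

\begin{proof}
Write $M=\|q\|_2^2$ and $\Sigma=\sum_j(\im\l_j-y)_+$. Since $|a|\le1$, the
canonical factorization of $a$ in the half-plane $\im\l>y$ gives, for $Y>y$,
$$
-\log|a(iY)|\ge\frac1\pi\int_\R
\frac{-(Y-y)\log|a(s+iy)|}{s^2+(Y-y)^2}\,ds
+\sum_{\im\l_j>y}\log\Bigl|\frac{iY-\bar\l_j-2iy}{iY-\l_j}\Bigr| .
$$
Multiply by $\e Y$ and let $Y\to\infty$. By \eqref{large}, \eqref{ap} and
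Fatou's lemma,
\begin{equation}\label{trace}
P:=\iint p\,dx\,ds\le\frac{\pi}{4y}(M-4\e\Sigma).
\end{equation}
Here and below $\l=s+iy$, with $y$ fixed and $s\in\R$.

We now bound $P$ from below. The operator $K=(\e\partial_x-2i\l)^{-1}$ is
convolution with $\e^{-1}e^{2i\l x/\e}\mathbf 1_{x>0}$. The operator $K^*K$
has symbol $((\e\xi-2s)^2+4y^2)^{-1}$, and it is convolution with
$(4y\e)^{-1}e^{(2isx-2y|x|)/\e}$. Integrating the symbol in $s$ gives
\begin{equation}\label{planch}
\int_\R\langle Kf_1,Kf_2\rangle\,ds=\frac{\pi}{4y}\langle f_1,f_2\rangle
\qquad(f_1,f_2\in L^2(\R)).
\end{equation}
Put $q_1=q\mathbf 1_{\{|q|\le c\}}$, $q_2=q-q_1$, $G=-K\bar q_1$ and
$H=K^*G$. The formula for the kernel of $K^*K$, together with Plancherel's
theorem in $s$, shows that for every $x$
\begin{equation}\label{H}
|H|\le\frac{c}{4y^2},\qquad \int_\R|H|^2ds\le\frac{\pi c^2}{32y^3}.
\end{equation}

For almost every $s$ we have $p\in L^1(dx)$, and hence $n\in L^2(dx)$. Since
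$n$ is bounded, \eqref{bloch} gives
$$
n=G-K\bar q_2+K(2\bar qp+4ypn).
$$
Take the scalar product with $G$. We have
$\re\langle n,G\rangle\le\frac12\|G\|_2^2+\frac12\int p\,dx$ and
$|n|\le\frac12$. Therefore
$$
\tfrac12\|G\|_2^2\le\tfrac12\int p\,dx+\re\langle K\bar q_2,G\rangle
+\int(2|q_1|+2y)\,p|H|\,dx+2\int|q_2|\,p|H|\,dx .
$$

Integrate this inequality in $s$. By \eqref{planch}, the left-hand side gives
$\frac{\pi}{8y}\|q_1\|_2^2$. The second term on the right gives $0$, because
$q_1\bar q_2=0$. By \eqref{H} and \eqref{trace}, the third term gives at most
$cP/y\le\pi cM/(4y^2)$. For the last term we use the Cauchy--Schwarz
inequality and $p^2\le p$, which bound it by
$$
2\Bigl(M\frac{\pi c^2}{32y^3}\Bigr)^{1/2}P^{1/2}\le\frac{\pi cM}{4y^2}.
$$
Altogether,
$$
\|q_1\|_2^2\le\frac{4y}{\pi}P+\frac{4cM}{y}\le M-4\e\Sigma+\frac{4cM}{y}.
$$
Since $\|q_2\|_2^2=M-\|q_1\|_2^2$, this is the assertion.
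\end{proof}

\section{Application to the focusing nonlinear Schr\"odinger equation}

We now prove Theorem \ref{main}. Let $\nu$ be given by Theorem \ref{eig}, and
put
$$
y=\nu/2,\qquad c=\min\bigl(\nu/2,\ \nu^2,\ \nu^3/(8M)\bigr).
$$
The mass and the eigenvalues do not depend on time. Proposition \ref{mass},
applied to $q=\psi(\cdot,t)$, therefore gives for all $t$ and all small $\e$
$$
\int_{\{|\psi|>c\}}|\psi|^2dx\ge2\nu^2-\frac{8cM}{\nu}\ge\nu^2\ge c .
$$
This is \eqref{stay}.

By Theorem \ref{global}, $\rho\le c^2/2$ for large $t$. Then
$|\psi|^2-\rho\ge\frac12|\psi|^2$ on the set $\{|\psi|>c\}$, and the first
inequality in \eqref{fail} follows.

For the second inequality we use the virial identities
\begin{equation}\label{virial}
\frac{d^2}{dt^2}\int x^2|\psi|^2dx=2E_\e+\int|\psi|^4dx,\qquad
\frac{d^2}{dt^2}\int x^2\rho\,dx=2E_0+\int\rho^2dx,
\end{equation}
where $E_\e=\int(\e^2|\psi_x|^2-|\psi|^4)dx$ and
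$E_0=\int(\rho u^2-\rho^2)dx$ are conserved. The first identity is classical
for Schwartz solutions, and the second is checked in Appendix A. At $t=0$ we
find $E_\e-E_0=\e^2\int (A')^2dx\ge0$.

The function $V(t)=\int x^2(|\psi|^2-\rho)dx$ satisfies $V(0)=V'(0)=0$. By
\eqref{stay} and Theorem \ref{global},
$$
V''(t)\ge c^3-\frac{2A_0^2M}{1+t}.
$$
Hence $V(t)\ge\frac12c^3t^2-2A_0^2Mt\log(1+t)$. This is at least $c^3t^2/4$
for $t\ge T$, with $T$ independent of $\e$. \qed

\appendix

\section{Global solution of the elliptic system}

We prove Theorem \ref{global}. The use of an expanding velocity to obtain
global solutions goes back, for hyperbolic Euler systems, to Grassin and
Serre \cite{gs}. The norm below is of a type familiar from proofs of the
Cauchy--Kovalevskaya theorem \cite{saf}.

We look for particle paths $X(\alpha,t)$ with $J=X_\alpha>0$ and
\begin{equation}\label{lag}
X_{tt}=J^{-1}\partial_\alpha(A^2/J),\qquad X|_{t=0}=\alpha,\quad
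X_t|_{t=0}=S'(\alpha).
\end{equation}
Then $\rho(X,t)=A(\alpha)^2/J$ and $u(X,t)=X_t$ solve \eqref{euler}. Put
$$
J=(1+t)j,\qquad \tau=\frac{t}{1+t},\qquad \theta=1-\sqrt{1-\tau},
$$
so that $t\ge0$ corresponds to $0\le\theta<1$. The $\alpha$-derivative of
\eqref{lag} is
\begin{equation}\label{jeq}
j_{\tau\tau}=\frac{1}{2(1-\tau)}\,
\partial_\alpha\bigl(A^2(j^{-2})_\alpha+2(A^2)'j^{-2}\bigr),\qquad
(j,j_\tau)|_{\tau=0}=(1,v').
\end{equation}

Fix $\alpha_0\in\R$ and its radius $r$ from (A2). Put
$\alpha=\alpha_0+r\zeta/2$ and $m(\zeta)=4A^2/r^2$. For $|\zeta|<1$, (A2) and
Cauchy's inequality give $|m|,|m_\zeta|\le4c_0^2$ and
$|v'|,|\partial_\zeta v'|\le c_0$. Integrating \eqref{jeq} twice, we obtain
\begin{equation}\label{fix}
j=1+(2\theta-\theta^2)v'+\mathcal T(j^{-2}),
\end{equation}
where
$$
\mathcal Tf=\int_0^\theta
\frac{(\theta-\theta')(2-\theta-\theta')}{1-\theta'}\,
g_\zeta(\zeta,\theta')\,d\theta',\qquad g=mf_\zeta+2m_\zeta f .
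$$
We solve \eqref{fix} among holomorphic functions on the complex domain
$$
|\theta|<1,\qquad d:=1-|\zeta|-|\theta|/2>0,
$$
with the Banach algebra norm $\|f\|=\sup|f|+\sup d^{1/2}|f_\zeta|$.

We have $|g|\le Cc_0^2\|f\|d^{-1/2}$. Cauchy's inequality on circles of
radius $d/2$ gives
$$
|g_\zeta|\le Cc_0^2\|f\|d^{-3/2},\qquad
|g_{\zeta\zeta}|\le Cc_0^2\|f\|d^{-5/2}.
$$
For $\theta'$ on the segment $[0,\theta]$, put
$d'=d(\zeta,\theta')=d+|\theta-\theta'|/2$. Since
$|\theta-\theta'|\le1-|\theta'|\le|1-\theta'|$, the kernel of $\mathcal T$
has modulus at most $3|\theta-\theta'|\le6d'$. Therefore
$$
|\mathcal Tf|\le Cc_0^2\|f\|\int_d^1\sigma^{-1/2}d\sigma,\qquad
|\partial_\zeta\mathcal Tf|\le Cc_0^2\|f\|\int_d^1\sigma^{-3/2}d\sigma,
$$
and so $\|\mathcal Tf\|\le Cc_0^2\|f\|$, with $C$ absolute. The map
$j\mapsto j^{-2}$ is bounded and Lipschitz on the ball $\|j-1\|\le\frac12$.
We fix $c_0$ so small that the right-hand side of \eqref{fix} is a
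contraction of this ball.

The fixed point is real for real arguments, and it is defined for
$|\zeta|<\frac12$ and $0\le\theta<1$. The solutions for different $\alpha_0$
agree where they overlap, because \eqref{jeq} determines their Taylor series
in $\tau$. We thus obtain an analytic function $J$ on $\R\times[0,\infty)$
with
$$
\tfrac12(1+t)\le J\le\tfrac32(1+t).
$$
Define $X$ by integrating \eqref{lag} twice in $t$. Then $X_\alpha=J$, so
$X(\cdot,t)$ is an analytic diffeomorphism of $\R$. This proves Theorem
\ref{global}.

It remains to check the second identity in \eqref{virial}. Since $r\ge r_0$,
the functions $j_\alpha$ and $j_{\alpha\alpha}$ are bounded. Hence $X_{tt}$
and $J_{tt}$ are $O(e^{-2|\alpha|})$. On bounded time intervals it follows
that $X,X_t=O(1+|\alpha|)$ and $J_t=O(1)$, which justifies the integrations
by parts below. By \eqref{lag},
$A^2X_{tt}=\frac12\partial_\alpha(A^4/J^2)$. Therefore
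$E_0=\int(A^2X_t^2-A^4/J)\,d\alpha$ is constant, and
$$
\frac{d^2}{dt^2}\int A^2X^2d\alpha
=\int\Bigl(2A^2X_t^2-\frac{A^4}{J}\Bigr)d\alpha=2E_0+\int\rho^2dx .
$$

\section{Convergence under a uniform analyticity condition}

We prove Proposition \ref{conv}. We combine the pseudoconformal
transformation with Grenier's complex amplitude \cite{gre}, working in
analytic spaces as in \cite{cg} and with a norm of the type used in
\cite{dr}.

With $\tau$ and $\theta$ as in Appendix A, and $y=x/(1+t)$, write
$$
\psi=(1+t)^{-1/2}e^{ix^2/(2\e(1+t))}\varphi(y,\tau).
$$
Then \eqref{nls} becomes
\begin{equation}\label{lens}
i\e\varphi_\tau+\frac{\e^2}{2}\varphi_{yy}
+\frac{|\varphi|^2\varphi}{1-\tau}=0,\qquad \varphi|_{\tau=0}=A .
\end{equation}
Suppose that $U=(W,b)$, with $W$ real, solves
\begin{equation}\label{gren}
\begin{gathered}
W_\theta+\frac{W}{1-\theta}=2(|b|^2)_y-2WW_y,\\
b_\theta-i\e(1-\theta)b_{yy}=-2Wb_y-bW_y,
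\end{gathered}
\end{equation}
with $U|_{\theta=0}=(0,A)$. Put
$\Phi=\int_0^\theta(2|b|^2-W^2)(1-\theta')^{-1}d\theta'$. Then
$(1-\theta)\Phi_y=W$, and $be^{i\Phi/\e}$ solves \eqref{lens}.

Let $N_r=\int e^{r|\xi|}|\hat A|\,d\xi$, where
$A=\int e^{iy\xi}\hat A\,d\xi$. For $0<\theta_0\le1$ we use the norm
$$
\|U\|=\int\sup_{0\le\theta<\theta_0}
e^{w(\theta)|\xi|}|\hat U(\xi,\theta)|\,d\xi,\qquad
w(\theta)=r\Bigl(1-\frac{\theta}{2\theta_0}\Bigr).
$$
The propagators of the left-hand sides of \eqref{gren} are Fourier
multipliers of modulus at most $1$. Duhamel's formula thus takes the form
$U=U^{\rm lin}_\e+B_\e(U,U)$, with $\|U_\e^{\rm lin}\|\le N_r$ and $B_\e$
real bilinear.

If $\xi=\xi_1+\xi_2$ and $\omega=|\xi_1|+|\xi_2|-|\xi|$, then
$|\xi_1|,|\xi_2|\le|\xi|+\omega$. Since $w\ge r/2$,
$$
\int_0^\theta e^{(w(\theta)-w(\theta'))|\xi|-w(\theta')\omega}
(|\xi|+\omega)\,d\theta'\le\frac{3\theta_0}{r}.
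$$
Hence $B_\e$ has norm at most $C\theta_0/r$, uniformly in $\e\ge0$. If
$\theta_0N_r/r$ is below an absolute constant, the contraction principle
gives a solution $U_\e$ for every $\e\ge0$, with a uniform contraction
constant. By dominated convergence, $U_\e^{\rm lin}\to U_0^{\rm lin}$ and
$B_\e(U_0,U_0)\to B_0(U_0,U_0)$ in norm. Therefore $U_\e\to U_0$ in norm, and
in particular uniformly.

For $\e>0$, both $b_\e e^{i\Phi_\e/\e}$ and $\varphi$ are solutions of
\eqref{lens} that are continuous with values in the Wiener algebra. They
coincide by Gronwall's inequality. Hence $|\psi|^2=|b_\e|^2/(1+t)$. For
$\e=0$, the functions $|b_0|^2/(1+t)$ and $(x+\partial_y\Phi_0)/(1+t)$ solve
\eqref{euler}. They are holomorphic in $x$ near $\R$ and $C^1$ in $t$. Such
solutions are unique by the abstract Cauchy--Kovalevskaya theorem \cite{nis},
so they are those of Theorem \ref{global}.

Under (A1), $N_r$ is finite for some $r>0$, and we take $\theta_0$ small. For
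$A=\eta\sech x$ we have $N_1\le C\eta$. If $\eta$ is small we can then take
$\theta_0=1$, which covers all $t\ge0$. \qed

\end{document}
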